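# Efimov effect for a system of N particles: counting law and zero-range limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ quantum particles with arbitrary masses and statistics, interacting through short-range pair potentials. The bottom $\Sigma$ of the essential spectrum may be attained by any number of break-up channels, and the subsystems may have resonances or eigenvalues at threshold. Under a non-degeneracy condition on the subsystems, we prove that the number of eigenvalues below $z<\Sigma$ equals $\mathcal C\,|\log(\Sigma-z)|+O(1)$. Here $\mathcal C=(2\pi)^{-1}\operatorname{Tr}\Lambda_-^{1/2}$, and $\Lambda$ is the angular part of a scale-invariant zero-range Hamiltonian. For non-degenerate systems without discrete spectrum we prove norm resolvent convergence to such a Hamiltonian, with a power rate. In particular, for three-dimensional mixtures in which only pairs are resonant, the $N$-body Efimov effect occurs exactly when the zero-range energy is unbounded from below.

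## 1. Introduction

Three particles in dimension three can have infinitely many bound states although their interactions are short range and no pair is bound. This happens when at least two pairs have a zero-energy resonance, as Efimov found in 1970 [1]. Proofs were given by Yafaev [2] and by Ovchinnikov and Sigal [3]. Sobolev [4] and Tamura [5] then showed that the number of eigenvalues below $z<0$ satisfies

$$\mathcal N(z)\sim \mathcal C\,|\log|z||,\qquad z\to0^-, \tag{1.1}$$

with $\mathcal C$ depending only on the masses. Basti and Teta [6] treated two identical fermions of mass one and a particle of mass $m$. They proved (1.1) for $m<m_*\simeq 1/13.607$ and finiteness of the discrete spectrum for $m>m_*$.

The physical explanation applies to any number of particles. At large distances the potentials are replaced by boundary conditions, the problem becomes scale invariant, and the hyper-radius separates from the angles [7]. A negative eigenvalue of the angular operator then produces infinitely many levels. On this basis, numerical work predicts a four-body effect for three heavy fermions and a light particle when the mass ratio lies between $13.384$ and $13.607$ [8]. A five-body effect is predicted between $13.279$ and $13.384$ [9]. Resonances of larger clusters lead to other scale-invariant models [10].

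Much less has been proved for $N\ge4$. Finiteness of the discrete spectrum is known under restrictions on the virtual levels of the subsystems [11, 12]. Wang [13] stated a logarithmic lower bound for a threshold given by three bound clusters; its proof was questioned in [14]. Two-cluster thresholds are analysed in [15]. Rau and Schulz [16] obtained infinitely many bound states for four planar particles with three-body forces. The replacement of potentials by boundary conditions has been justified for two particles [17], for three particles on a line [18], and for $N$ particles in the plane [19]. We know of no analogue of (1.1) for general $N$.

In this paper we justify the scale-invariant description for every $N$ and obtain (1.1) with a bounded remainder. We allow any masses, any statistics and any threshold structure. The one restriction is that the subsystems are not in either of two borderline situations. Some such restriction is necessary, as the super Efimov effect [20] shows.

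We do not use Faddeev equations. The proof is an induction on the size of the subsystems. Away from the point where all particles coincide, the Hamiltonian is locally a tensor sum of smaller ones, whose zero-range limits are already known. We glue these limits together, keeping a power rate of convergence. The rate lets us compare a Birman–Schwinger operator with a convolution in the variable $\log|x|$, a reduction modelled on [4, 6]. This comparison gives the counting law. It also gives the asymptotics of zero-energy solutions, in the manner of Kondrat'ev [21], and these determine the boundary condition at the origin needed for the next inductive step. The other tools are standard: IMS localization, Agmon estimates [22], $\Gamma$-limits [23] and Krein's formula.

The paper is organized as follows. Section 2 contains the assumptions and the results. Section 3 deals with limits of subsystems and their products. In section 4 we construct $\Lambda$, and in section 5 we find the leading term of the Birman–Schwinger operator. Section 6 closes the induction, and section 7 proves the theorems.

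## 2. Notation and main result

We consider $N\geq 2$ particles in $\mathbb R^d$ with masses $m_i$. The case of main interest is $d=3$. The particles are divided into species, each of which is bosonic or fermionic. The real potential $v_{ij}(y)=v_{ji}(-y)$ depends only on the species of $i$ and $j$. We assume

**(A1)** $\;|v_{ij}(y)|\le C\langle y\rangle^{-2-\eta}$ for some $\eta\in(0,1]$.

A *cluster* is a non-empty set $S$ of particles. Its configuration space $X^S=\{\sum_{i\in S}m_ix_i=0\}$ carries the scalar product $2\sum m_ix_i\cdot y_i$. Let $\mathcal H_S\subset L^2(X^S)$ be the subspace with the symmetry required by the statistics. We set

$$H_S=-\Delta+\sum_{i<j\in S}v_{ij}(x_i-x_j)\ \text{ on }\mathcal H_S,\qquad E_S=\inf\sigma(H_S),\qquad \mathcal K_S=\ker(H_S-E_S).$$

For a single particle, $\mathcal K_S=\mathbb C$ and $E_S=0$. We write $w(x)=\langle x\rangle^{-1}$ and denote by $k[u]$ the quadratic form of an operator $k$.

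A partition $a$ of $S$ gives an orthogonal decomposition $x=x^a+x_a\in X^a\oplus X_a$. Here $X^a=\bigoplus_{D\in a}X^D$, and $x_a$ describes the centres of mass of the clusters. Put $E_a=\sum_{D\in a}E_D$ and $\mathcal K_a=\bigotimes_{D\in a}\mathcal K_D$. By the HVZ theorem [24],

$$\Sigma_S:=\inf\sigma_{\rm ess}(H_S)=\min_{|a|\ge2}E_a .$$

Let $\mathcal T_S$ be the set of partitions attaining this minimum. We call $S$ *gapless* if $|S|\ge 2$ and $E_S=\Sigma_S$, and *gapped* otherwise. In the gapped case $\mathcal K_S$ is finite dimensional and its elements decay exponentially [24].

For the whole system we omit the index $S$. The number of eigenvalues of $H$ below $z<\Sigma$ is $\mathcal N(z)$.

**Definition 1.** Let $D$ be gapless and $h_D=H_D-\Sigma_D$. Let $Z_D$ be the space of symmetric solutions of $h_D\psi=0$ with $w\psi\in L^2$. We say that $D$ is *regular* if the following hold.

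- **(R1)** For some $c>0$, $\;h_D[u]\ge c\|wu\|^2$ for all $u$ supported outside a sufficiently large ball.
- **(R2)** If $\psi\in Z_D$ and $w^\delta\psi\in L^2$ for all $\delta>0$, then $w^{-\delta}\psi\in L^2$ for some $\delta>0$.

We say that $D$ is *subcritical* if $h_D\ge cw^2$ for some $c>0$.

Thus a regular cluster may have resonances and threshold eigenvalues, but none on the border between the two. A subcritical cluster is regular with $Z_D=0$, because $h_D[\chi\psi]=\||\nabla\chi|\psi\|^2$ for $\psi\in Z_D$ and any cut-off $\chi$. Our second assumption is

**(A2)** Every gapless cluster belonging to a partition in $\mathcal T$ is regular.

The zero-range model acts on the *channel space* $\mathcal M_S^\circ$. It consists of the families

$$f=(f_a)_{a\in\mathcal T_S},\qquad f_a\in L^2(X_a)\otimes\mathcal K_a\subset L^2(X^S),$$

such that each permutation $\pi$ of identical particles carries $f_a$ to $\pm f_{\pi a}$, with the sign given by the statistics. The norm is $\|f\|^2=\sum\|f_a\|^2$, and we set $If=\sum_af_a\in\mathcal H_S$. On channel spaces, supports, dilations and multiplication operators always refer to the variable $x_a$.

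Write $x_a=e^t\omega$ with $|\omega|=1$. The *profile* of $f$ is the function $t\mapsto\big(e^{t\dim X_a/2}f_a(e^t\,\cdot)\big)_a$. It identifies $\mathcal M^\circ_S$ with $L^2(\mathbb R;\mathfrak h_S)$, where $\mathfrak h_S$ is a space of functions on the unit spheres of the $X_a$. The zero-range energy will have the form

$$\int_{\mathbb R}\big(\|g'(t)\|^2+\Lambda[g(t)]\big)\,dt,\qquad g=\text{profile of }|x|^{-1}f. \tag{2.1}$$

**Theorem 1.** *Assume (A1) and (A2). The operator $\Lambda$ on $\mathfrak h$ constructed in Proposition 1 is self-adjoint, bounded below and has compact resolvent. If $\lambda_1\le\lambda_2\le\dots$ are its eigenvalues, then*

$$\mathcal N(z)=\mathcal C\,|\log(\Sigma-z)|+O(1)\quad(z\to\Sigma^-),\qquad \mathcal C=\frac1{2\pi}\sum_{\lambda_j<0}\sqrt{|\lambda_j|}. \tag{2.2}$$

*Hence the discrete spectrum of $H$ is finite if $\Lambda\ge0$. Otherwise it is infinite, and the eigenvalues satisfy $ce^{-n/\mathcal C}\le\Sigma-z_n\le Ce^{-n/\mathcal C}$.*

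**Theorem 2.** *Assume also that the whole system is gapless and regular. Then $\mathcal K$ is finite dimensional. There are $\delta>0$ and an operator $L\geq0$ on $\mathcal M^\circ\oplus\mathcal K$, homogeneous of degree $-2$ under dilations, such that*

$$\kappa^2\,\big\|(H-\Sigma+\kappa^2)^{-1}-I(L+\kappa^2)^{-1}I^*\big\|\le C\kappa^{\delta},\qquad 0<\kappa\le1 .$$

*Here $I$ acts on $\mathcal K$ as the inclusion. On functions supported away from the origin, the form of $L$ is (2.1).*

After a dilation, Theorem 2 is a statement of norm resolvent convergence for the potentials $\kappa^{-2}v_{ij}(\cdot/\kappa)$ as $\kappa\to0$.

**Remark 1.** Each gapless cluster $D$ has its own angular operator $\Lambda_D$, once the smaller clusters are known to be regular. We show that $D$ can be irregular only if $0$ or $1$ is an eigenvalue of $\Lambda_D$. In particular, (A2) holds automatically if $d=3$ and the partitions in $\mathcal T$ have at most three members.

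Assumption (A2) cannot simply be omitted. Three planar fermions with a $p$-wave resonance violate (R2), and for them $\mathcal N(z)$ grows like $\log|\log|z||$ [20]. We do not treat irregular subsystems.

The model becomes explicit when $d=3$ and only pairs are resonant. Consider a configuration in which no three particles coincide, so that the coinciding pairs are disjoint. Near it, take the Laplacian with a point interaction of infinite scattering length [17] for each coinciding resonant pair. These local forms define the *zero-range form* $\mathcal F$ on functions in $\mathcal H$ whose support is compact and avoids all triple coincidences. It depends only on the masses, the statistics and the set of resonant pairs.

**Theorem 3.** *Let $d=3$ and $N\ge3$, and assume (A1). Suppose that $H_D\ge0$ and $\mathcal K_D=0$ for each pair $D$. Suppose also that*

$(*)$ *every proper cluster with at least three particles has $E_D=0$ and is subcritical.*

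*i) Then (A2) holds, $\Sigma=0$, $\mathcal M^\circ=\mathcal H$, and $\Lambda$ is the angular part of $\mathcal F$. The operator $H$ has infinitely many negative eigenvalues if and only if $\mathcal F$ is unbounded from below. If the whole system is subcritical, then $L$ is the Friedrichs extension of $\mathcal F$.*

*ii) Consider two species, and fix a potential between different species satisfying the assumptions on pairs. Suppose that the zero-range form of each proper cluster with at least three particles is bounded below by $c|x|^{-2}$ with $c>0$. Then $(*)$ holds for a suitable repulsive $C_c^\infty$ potential between identical particles.*

So every $N$-body effect of the two-species zero-range model with strictly stable subsystems is realized by a Schrödinger operator, with the predicted constant. This is the criterion used in [8, 9]. We do not verify the numerical values found there.

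## 3. Subsystems and their zero-range limits

From now on $\delta>0$ may decrease from line to line, and cut-off functions are smooth and symmetric. Let $U_R$ be the unitary dilation $u\mapsto \text{const}\cdot u(R\,\cdot)$, and put

$$k_R=R^2U_RkU_R^{-1},\qquad I_R=U_RIU_R^{-1}.$$

We write $T_R\simeq T'_R$ if $\|T_R-T_R'\|\le CR^{-\delta}$ for large $R$.

We need two more kinds of channel space. For a cluster $D$, put $\mathcal M_D=\mathcal K_D$ if $D$ is gapped, and $\mathcal M_D=\mathcal M_D^\circ\oplus\mathcal K_D$ if it is gapless. The summand $\mathcal K_D$ is the channel of the trivial partition and is located at the origin. For a partition $b$ with $|b|\ge2$, put

$$\mathcal H_b=\bigotimes_{D\in b}\mathcal H_D\otimes L^2(X_b),\qquad \mathcal M_b=\bigotimes_{D\in b}\mathcal M_D\otimes L^2(X_b),\qquad k_b=\sum_{D\in b}(H_D-E_D)-\Delta_{x_b}.$$

The channels of $\mathcal M_b$ are the refinements $a$ of $b$ with $E_a=E_b$.

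In this section all spaces $\mathcal K_D$ that occur are assumed finite dimensional, with $w^{-\delta}\mathcal K_D\subset L^2$. On the channel $a$, let $\mathrm{sep}(x_a)$ be the least distance between two clusters of $a$, with $\mathrm{sep}=\infty$ if $|a|=1$.

The map $I$ is neither local nor a contraction, so we truncate it. Let $\ell(x)$ be a symmetric function with $R^{1/3}\le\ell\le R^{1/2}$. Let $\Omega_a$ be the set where $|x_i-x_j|\le\ell(x)$ holds exactly for the pairs lying in the same cluster of $a$. Let $V=V_R$ be the map $f\mapsto\sum_a1_{\Omega_a}f_a$, conjugated by $U_R$. Unless stated otherwise, $\ell=R^{1/2}$. All estimates are uniform in $\ell$.

**Lemma 1.** *$V$ is a contraction. Both $V$ and $V^*$ enlarge supports by at most $CR^{-1/2}$, and $\|\chi V-V\chi\|\le CR^{-1/2}\operatorname{Lip}\chi$. Moreover*

$$\|(V-I_R)f\|+\|(1-V^*V)f\|\le CR^{-\delta}\|f\|+C\|1_{\mathrm{sep}<CR^{-1/2}}f\|. \tag{3.1}$$

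*Proof.* We argue before scaling. The sets $\Omega_a$ are disjoint, and $|x^a|\le C\sqrt R$ on $\Omega_a$. This gives the first claims and shows that $V^*V$ is diagonal in $a$. If $\mathrm{sep}(x_a)\ge C\sqrt R$ and $|x^a|\le cR^{1/3}$, then $x\in\Omega_a$. The part of $f_a$ with $|x^a|>cR^{1/3}$ has norm at most $CR^{-\delta}\|f\|$. ∎

**Definition 2.** Let $k\ge0$, and let $L\ge0$ be homogeneous of degree $-2$ on the corresponding channel space. We write $k\to L$ if

$$(k_R+1)^{-1}\simeq I_R(L+1)^{-1}I_R^*,\qquad \|1_{\mathrm{sep}<\varepsilon}(L+1)^{-1/2}\|\le C\varepsilon^\delta. \tag{3.2}$$

Put $G=(k_R+1)^{-1}$ and $G'=(L+1)^{-1}$. By Lemma 1, (3.2) implies

$$G\simeq VG'V^*,\qquad V^*VG'\simeq G',\qquad GV\simeq VG',\qquad G\simeq GVV^*. \tag{3.3}$$

We also need a weaker limit, which always exists. Fix a free ultrafilter on the positive integers $R$. Write $u_R\to f$ if $\|u_R-V_Rf\|\to0$ along it. By (3.1), $\|V_Rf\|\to\|f\|$. For $k\ge0$ define

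$$\Gamma_k[f]=\inf\big\{\lim k_R[u_R]\;:\;u_R\to f\big\}.$$

This functional satisfies the parallelogram law. A diagonal argument shows that it is lower semicontinuous. It is therefore a closed quadratic form.

**Lemma 2.** *Suppose that $k\to L$.*

*i) If $\mu\ge1$ and $0\le W\le\mu/2$, then*
$$\|(k_R+W+\mu)^{-1}-V(L+W+\mu)^{-1}V^*\|\le CR^{-\delta}(1+\operatorname{Lip}W).$$

*ii) $\|e^{-\tau k}-Ie^{-\tau L}I^*\|\le C\tau^{-\delta}$ for $\tau>0$.*

*iii) $\Gamma_k$ is the form of $L$.*

*Proof.* i) For $W=0$, use (3.2) at the scale $R/\sqrt\mu$ and Lemma 1. In general, expand both resolvents in powers of $W$ and move $V$ through each factor. The errors form a convergent series.

ii) We have $e^{-k_R}=\Phi(G)$ for some $\Phi\in C_c^\infty(\mathbb R)$ with $\Phi(0)=0$. Since $\|e^{i\sigma G}V-Ve^{i\sigma G'}\|\le|\sigma|\,\|GV-VG'\|$, (3.3) gives

$$\Phi(G)\simeq\Phi(G)VV^*\simeq V\Phi(G')V^*\simeq I_R\Phi(G')I_R^*.$$

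Now take $R=\sqrt\tau$.

iii) Let $u_R\to f$. For every $\varphi$,

$$(k_R+1)[u_R]\ge2\operatorname{Re}\langle u_R,V\varphi\rangle-\langle V\varphi,GV\varphi\rangle\longrightarrow 2\operatorname{Re}\langle f,\varphi\rangle-\langle\varphi,G'\varphi\rangle .$$

Maximizing over $\varphi$ gives $\Gamma_k\ge L$. For $f=G'\varphi$, equality is attained by $u_R=GV\varphi$. Such $f$ form a core for $L$, and $\Gamma_k$ is lower semicontinuous. ∎

Let $\nu>-1$ and $\gamma\in\mathfrak h$, and consider the profiles $r^{1+\nu}v(r)\gamma$ with $r=e^t$. On these we define the Bessel operator $\mathcal B_\nu$ by the form $\int_0^\infty|v'|^2r^{2\nu+1}dr$, with its maximal domain. Away from $r=0$ this form is (2.1) with $\Lambda=\nu^2$. For $\nu\ge0$, $\mathcal B_\nu$ is the Friedrichs extension.

**Definition 3.** A cluster $D$ has *property (L)* if:

- $\mathcal K_D$ is finite dimensional and $w^{-\delta}\mathcal K_D\subset L^2$;
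- $H_D-E_D\to L_D$ for an operator $L_D$ that vanishes on $\mathcal K_D$;
- in the gapless case, $L_D=\bigoplus_j\mathcal B_{\nu_j}$ on $\mathcal M_D^\circ$ along an orthonormal basis of $\mathfrak h_D$, with finitely many $\nu_j$ below any given number.

Gapped clusters clearly have property (L).

**Lemma 3.** *If all $D\in b$ have property (L), then $k_b\to L_b:=\sum_DL_D-\Delta_{x_b}$. On functions with compact support not containing $0$, the form of $L_b$ is (2.1), with an operator $\Lambda_b\ge0$ that has compact resolvent.*

*Proof.* The estimate in Lemma 2 ii) is stable under tensor products. Its Laplace transform is the first condition in (3.2).

For the second condition, suppose that two clusters of a channel are at distance less than $\varepsilon$. If they lie in the same $D$, use (3.2) for $L_D$. Otherwise $x_b$ lies in a slab of width $C\varepsilon$, and the $H^1(X_b)$ norm gives the bound $C\varepsilon^{1/2}$.

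The operator $L_b$ is a direct sum of operators given by Dirichlet integrals in the variables $(r_1,\dots,r_p,x_b)$. The weights are $\prod r_i^{2\nu_i+1}$, and $|x|^2=\sum r_i^2+|x_b|^2$. Since the weights are homogeneous, polar coordinates give (2.1). On each summand, $\Lambda_b$ is an angular Dirichlet form plus $\big(\sum(\nu_i+1)+\frac12\dim X_b-1\big)^2$.

Finally, $\mathcal B_\nu+r^2$ has the eigenvalues $4n+2\nu+2$, $n\ge0$. So $L_b+|x|^2$ has compact resolvent. Testing with $g=\xi(t)\gamma$ for a fixed $\xi\in C_c^\infty$ shows that $\Lambda_b$ has compact resolvent too. ∎

## 4. The angular operator

In sections 4–6 we fix a cluster $S$ with $|S|\ge2$ and omit the index $S$. **We assume that every member of every partition in $\mathcal T$ has property (L).** Put $h=H-\Sigma$.

Let $y\ne0$, and let $b$ be the partition into groups of particles that coincide at $y$. The stabilizer of $y$ consists of the permutations preserving each member of $b$. A narrow open circular cone $U$ around $y$ is invariant under the stabilizer and disjoint from its other images. On $U$, particles in different members of $b$ are at distance at least $c|x|$, so

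$$h=k_b+E_b-\Sigma+O(w^{2+\eta})\quad\text{on }U. \tag{4.1}$$

We call the union of the images of $U$ a *patch*. Up to a constant factor, restriction to $U$ identifies the functions of $\mathcal H$ supported in the patch unitarily with the functions of $\mathcal H_b$ supported in $U$.

If $b\in\mathcal T$, the same holds for $\mathcal M^\circ$ and $\mathcal M_b$. The identifications intertwine the maps $V$ on functions supported at distance $\gg R^{-1/2}$ from the complement of the patch. If $b\notin\mathcal T$, no channel meets the patch. We use these identifications without comment.

Choose a finite partition of unity $\sum\chi_j=1$, homogeneous of degree zero. We take it so fine that any two supports that meet outside the origin lie in a common patch. By (4.1) and the IMS formula, $h\ge-A_0w^2$ for some $A_0$. Fix $A\ge A_0+50$ and put $P=h+Aw^2$. Then

$$P\ge50w^2,\qquad \|w^{1+p}(P+\lambda)^{-1}w^{1-p}\|\le1\qquad(|p|\le7,\ \lambda\ge0). \tag{4.2}$$

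The second bound is Agmon's estimate. It follows from $\operatorname{Re}P[w^pu,w^{-p}u]\ge P[u]-p^2\|wu\|^2$. The case $\lambda=0$ is understood as a limit.

For any non-negative Schrödinger operator $k$, the IMS formula for the pair $\chi,\sqrt{1-\chi^2}$ with $|\chi|\le\frac12$ gives, after rescaling $\chi$,

$$k[\chi u]\le4\|\chi\|_\infty^2\,k[u]+2\||\nabla\chi|u\|^2. \tag{4.3}$$

By Lemma 1, this inequality passes to $\Gamma_k$.

**Proposition 1.** *There is a self-adjoint operator $\Lambda\ge50-A$ on $\mathfrak h$, independent of $A$ and with compact resolvent, such that $\Gamma_P$ is the form of*

$$P^\circ=\bigoplus_j\mathcal B_{\sqrt{\lambda_j+A}},$$

*the sum being taken along an eigenbasis of $\Lambda$. The operator $P^\circ$ satisfies the second condition in (3.2). It also satisfies (4.2) with $|x|^{-1}$ in place of $w$.*

*Proof.* Put $Q=\Gamma_P$. By (4.2), $Q\ge50|x|^{-2}$. By (4.3), dilated cut-offs at $0$ and at infinity are then uniformly bounded in the form norm. So the functions with compact support not containing $0$ form a core.

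*Locality.* Let $u_R\to f$. Let $\zeta^2+\zeta'^2=1$, with $\zeta=1$ near the support of $f$. The IMS formula gives $P_R[\zeta u_R]\le P_R[u_R]+o(1)$. So the approximating sequences can be supported in any uniform neighbourhood of $\operatorname{supp}f$. The same holds for $k_b$.

If the supports of $f$ and $f'$ are at positive distance, the IMS formula also gives $Q[f+cf']\ge Q[f]+|c|^2Q[f']$ for all $c\in\mathbb C$. Hence $Q[f,f']=0$.

Now let $f$ be supported in a patch, at positive distance from its complement. By (4.1) and Lemmas 2 iii) and 3,

$$Q[f]=L_b[f]+A\||x|^{-1}f\|^2, \tag{4.4}$$

and the two sides are finite together.

*Separation of variables.* Let $f$ have compact support not containing $0$. By (4.3), $Q[f]$ is comparable to $\sum_jQ[\chi_jf]$. In the identity $Q[f]=\sum_{j,k}Q[\chi_jf,\chi_kf]$, each non-zero term can be computed in a patch, with partition $b(j,k)$. By (4.4) and Lemma 3, $Q[f]$ equals (2.1) with $\Lambda+A$ in place of $\Lambda$, where

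$$\Lambda[\gamma]=\sum_{j,k}\Lambda_{b(j,k)}[\chi_j\gamma,\chi_k\gamma]. \tag{4.5}$$

Take $g=\xi(t)\gamma$ with $\xi$ fixed. Then the form norm of $\Lambda$ is seen to be equivalent to the sum of the form norms of the $\chi_j\gamma$ for the operators $\Lambda_{b(j,j)}$. So (4.5) is densely defined and closed, and its domain is compactly embedded. Letting $\xi$ spread out gives $\Lambda+A\ge50$.

The second condition in (3.2) follows by applying the one for $L_b$ to each $\chi_jf$. The bound (4.2) follows from (2.1) by Agmon's computation in the variable $t$. ∎

**Proposition 2.** *$P\to P^\circ$, uniformly for $A$ in bounded sets.*

*Proof.* Put

$$Y_\lambda=(P_R+\lambda)^{-1},\qquad \tilde Y_\lambda=V(P^\circ+\lambda)^{-1}V^*,\qquad \Theta_\lambda=Y_\lambda-\tilde Y_\lambda .$$

We must show that $\Theta_1\simeq0$. Let $\rho=R^{-\theta}$ with $\theta>0$ small, and let $\mu=\rho^{-4}$.

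*Step 1: at the energy $-\mu$ the resolvents are local.* We claim that

$$\|\Theta_\mu1_{|x|>\rho}\|\le C\rho^{10}. \tag{4.6}$$

It suffices to consider a unit vector $\varphi$ supported in $\operatorname{supp}\chi_j\cap\{|x|>\rho\}$. Let $b$ be the partition of a patch containing this set, and put

$$W=A\max(|x|,\rho/4)^{-2},\qquad P'=(k_b)_R+R^2(E_b-\Sigma)+W .$$

On the part of the patch where $|x|>\rho/4$, (4.1) gives $P_R-P'=O(R^{-\eta}\rho^{-4})$.

Choose cut-offs $\chi,\tilde\chi$ supported in that part, with gradients $O(1/\rho)$. We require $\chi=1$ within distance $c\rho$ of $\operatorname{supp}\varphi$, and $\tilde\chi=1$ within distance $c\rho$ of $\operatorname{supp}\chi$. Let $u=(P'+\mu)^{-1}\varphi$. Since $P'\ge0$ and $\rho\sqrt\mu=1/\rho$, Agmon's estimate gives

$$(P'+\mu)[(1-\chi)u]\le Ce^{-c/\rho}. \tag{4.7}$$

For every test function $v$,

$$(P_R+\mu)[\chi u,v]=\langle\varphi,v\rangle-(P'+\mu)[(1-\chi)u,\tilde\chi v]+O(R^{-\eta}\rho^{-4})\|v\| .$$

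By (4.3), $(P'+\mu)[\tilde\chi v]\le C(P_R+\mu)[v]$. Therefore

$$\|Y_\mu\varphi-\chi u\|\le Ce^{-c/\rho}+CR^{-\eta}\rho^{-4}.$$

If $b\notin\mathcal T$, then $\|u\|\le CR^{-2}$ and $V^*\varphi=0$, and we are done.

If $b\in\mathcal T$, repeat the argument with $P^\circ$, $L_b+W$ and $V^*\varphi$ in place of $P_R$, $P'$ and $\varphi$. This uses the locality of $Q$ and (4.4). The bound (4.7) holds for $L_b+W$ as well: apply it to $(k_b)_{R'}+W$, let $R'\to\infty$ with $\rho$ fixed, and use Lemma 2 i) and iii). So $(P^\circ+\mu)^{-1}V^*\varphi$ is exponentially close to $\chi(L_b+W+\mu)^{-1}V^*\varphi$.

By Lemma 2 i), the two local resolvents differ by $O(R^{-\delta}\rho^{-3})$, with $\delta$ independent of $\theta$. This proves (4.6) for small $\theta$.

*Step 2: return to the energy $-1$.* For $0<\lambda<\mu$, the resolvent identity gives

$$\Theta_\lambda=\big(1+(\mu-\lambda)Y_\lambda\big)\Big[\Theta_\mu\big(1+(\mu-\lambda)\tilde Y_\lambda\big)+(\mu-\lambda)V(P^\circ+\mu)^{-1}(V^*V-1)(P^\circ+\lambda)^{-1}V^*\Big]. \tag{4.8}$$

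Take $\lambda=1$. The first factor has norm at most $\mu$. The last term in the bracket is $O(R^{-\delta})$, by Lemma 1 and Proposition 1. The bound (4.2) for $P^\circ$ with $p=7$ gives $\|1_{|x|\le\rho}\tilde Y_11_{|x|>\sqrt\rho}\|\le C\rho^5$. Using (4.6) and $\|\Theta_\mu\|\le2/\mu$, we obtain for small $\theta$

$$\|\Theta_11_{|x|>\sqrt\rho}\|\le C\mu\,(\mu\rho^{10}+\rho^5+R^{-\delta})\le C\rho .$$

On functions supported in $|x|\le\sqrt\rho$, both $Y_1$ and $\tilde Y_1$ have norm $O(\sqrt\rho)$, by the Hardy inequality in (4.2). ∎

## 5. Leading term of the Birman–Schwinger operator

Let $\mathcal E$ be the completion of $H^1\cap\mathcal H$ in the norm $P[u]^{1/2}$. It is contained in $H^1_{\rm loc}$, by (4.3). We consider the bounded operators

$$B=wP^{-1}w,\qquad B^\circ=|x|^{-1}(P^\circ)^{-1}|x|^{-1}=(-\partial_t^2+\Lambda+A)^{-1},$$

where $\mathcal M^\circ$ is identified with $L^2(\mathbb R;\mathfrak h)$.

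Define $Jf=1_{|x|\ge r_0}\sum_a1_{\Omega_a}f_a$, without scaling and with $\ell(x)=|x|^{1/2}$. We take $r_0$ so large that $|x_a|\ge\max(1,|x|/2)$ on the sets involved. Then $J$ is a contraction.

For $j\ge0$, let $1_j$ be the indicator function of $2^j\le\langle x\rangle<2^{j+1}$. We call an operator $T$ *small* if

$$\|1_jT1_k\|\le C\,2^{-\delta\max(j,k)-3|j-k|}.$$

In this case $w^{-\sigma-\delta}Tw^{\sigma-\delta}$ is bounded for $|\sigma|\le2$, with a smaller $\delta$. Products of a small operator with $J$ or $J^*$ are small.

**Proposition 3.** *The operators $B-JB^\circ J^*$ and $(1-J^*J)B^\circ$ are small.*

*Proof.* By (4.2), both satisfy $\|1_jT1_k\|\le C2^{-7|j-k|}$. It therefore suffices to prove $\|1_jT1_k\|\le CR^{-\delta}$ for $R=2^{\max(j,k)+2}$ large and $|j-k|\le\theta\max(j,k)$, with some $\theta>0$.

Let $\ell$ be $|x|^{1/2}$, truncated to the interval $[R^{1/3},R^{1/2}]$. After scaling, $V$ coincides with $J$ on the two shells. The bound for $(1-J^*J)B^\circ$ now follows from (3.1) and Proposition 1.

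For the other operator, use (4.8) with $\mu=1$ and $\lambda\downarrow0$. By (4.2) with $p=\pm1$, the operators $1_{|x|\le1}Y_\lambda$ and $(P^\circ+\lambda)^{-1}1_{|x|\le2}$ are bounded uniformly in $\lambda$ and $R$. Proposition 2 then gives

$$1_{|x|\le1}\,\Theta_0\,1_{|x|\le1}\simeq0 .$$

On the two shells the scaled weights are $O(R^\theta)$. On $\Omega_a$ we have $|x_a|/\langle x\rangle=1+O(|x|^{-1})$. Multiplying by the weights gives the claim when $\theta$ is small. ∎

In particular $B\le(\lambda_1+A)^{-1}+Cw^{2\delta}$, which implies

$$h\ge(\lambda_1-Cw^{2\delta})\,w^2. \tag{5.1}$$

So $\lambda_1>0$ implies (R1). Conversely, passing to $\Gamma_P$ shows that (R1) implies $\lambda_1>0$, and that $h\ge0$ implies $\lambda_1\ge0$.

## 6. Low-energy behavior of a regular cluster

**Proposition 4.** *If $S$ is gapless and regular, then it has property (L). If $S$ is gapless and neither $0$ nor $1$ is an eigenvalue of $\Lambda$, then $S$ is regular.*

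*Proof.* In both cases $\lambda_1>0$, so (R1) holds. Put $s_j=\sqrt{\lambda_j}$ and $L^\circ=\bigoplus\mathcal B_{s_j}$. The form of $L^\circ$ is equivalent to that of $P^\circ$.

*Step 1: $Z$ is finite dimensional.* By (5.1), the form $h+C1_{|x|<r}$ is coercive on $\mathcal E$ for suitable $C$ and $r$. Restriction to a ball is compact from $\mathcal E$ to $L^2$. So $h$ is Fredholm on $\mathcal E$. Its kernel is $Z$, because the identity $h[\chi\psi]=\||\nabla\chi|\psi\|^2$ shows that the cut-offs of any $\psi\in Z$ converge in $\mathcal E$.

*Step 2: asymptotics of zero-energy solutions.* Write $L^2_\sigma=w^\sigma L^2$ and $T=B-JB^\circ J^*$. For $\psi\in Z$, put $u=w\psi$ and $f=J^*u$. Then $u=ABu$, and hence

$$f-AB^\circ f=e:=AJ^*Tu-A(1-J^*J)B^\circ f,\qquad u-Jf=ATu-Je .$$

Suppose that $u\in L^2_\sigma$ with $0\le\sigma\le1$. By Proposition 3, $e$ and $u-Jf$ belong to $L^2_{\sigma+\delta}$. Solving the first equation gives

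$$f=e+A(-\partial_t^2+\Lambda)^{-1}e .$$

Along an eigenvector with eigenvalue $s^2$, the inverse has the kernel $e^{-s|t-t'|}/2s$. Take $\sigma'\in(\sigma,\sigma+\delta)$ different from all $s_j$. The components of $f$ with $s>\sigma'$ sum to an element of $L^2_{\sigma'}$. Each component with $s<\sigma'$ is a multiple of $e^{-st}$ on $t>0$, modulo $L^2_{\sigma'}$.

We start from $\sigma=0$ and iterate finitely many times. There are two possible outcomes. Either $w^{-\delta}\psi\in L^2$, or

$$u-J(e^{-st}\gamma)\in L^2_{s+\delta}\quad\text{for some }s\le1\text{ and }0\neq\gamma\in\ker(\Lambda-s^2). \tag{6.1}$$

In the second case $\psi\notin L^2$, and $\psi$ violates (R2) exactly when $s=1$. This proves the last assertion of the proposition. For regular $S$, it also shows that $w^{-\delta}\mathcal K\subset L^2$.

For $s<1$, the vectors $\gamma$ that occur in (6.1) form, together with $0$, a subspace $\mathcal Y_s\subset\ker(\Lambda-s^2)$. We define $L$ to be

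- $\mathcal B_{-s}$ along $\mathcal Y_s$;
- $\mathcal B_s$ along the rest of each eigenspace $\ker(\Lambda-s^2)$;
- zero on $\mathcal K$.

Choose a basis $\psi_1,\dots,\psi_n$ of $Z$ as follows. It contains an orthonormal basis of $\mathcal K$, to which we assign the exponent $\sigma_i=1$. The other elements satisfy (6.1) with exponents $\sigma_i<1$ and orthonormal coefficients $\gamma_i$.

For $\sigma_i<1$, let $\psi_i^\infty$ have the profile $e^{(1-\sigma_i)t}\gamma_i$. Applying (3.1) on each dyadic shell, we can rewrite (6.1) as $w^{1-\sigma_i-\delta}(\psi_i-I\psi_i^\infty)\in L^2$. By scaling,

$$w\big(R^{\sigma_i-1}U_R\psi_i-V\psi_i^\infty\big)\simeq0. \tag{6.2}$$

To replace $I_R$ by $V$ here, we used the bound

$$\|1_{\mathrm{sep}<\varepsilon}\,w\psi_i^\infty\|\le C\varepsilon^\delta. \tag{6.3}$$

It holds because cutting off a ball of radius $r$ changes $w\psi_i^\infty$ by $O(r^{1-\sigma_i})$ and leaves a function of form norm $O(1/r)$. One then takes $r$ to be a small power of $\varepsilon$.

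*Step 3: removing the zero-energy solutions.* Choose compactly supported $e_i\in\mathcal H$ with $\langle e_i,\psi_j\rangle=\delta_{ij}$. Put

$$\Pi=\sum_i|e_i\rangle\langle e_i|,\qquad h'=h+\Pi .$$

By Step 1, $h'$ is coercive on $\mathcal E$, so $h'\ge cw^2$. We may take $c\le\lambda_1$. We claim that $h'\to L^\circ$.

Consider the operator-valued function

$$F_R(\zeta)=\big((h'+\zeta w^2)_R+1\big)^{-1}-I_R\big(L^\circ+\zeta|x|^{-2}+1\big)^{-1}I_R^* .$$

It is analytic on $\operatorname{Re}\zeta>-c$ and bounded there uniformly in $R$.

For $\zeta\in[A,A+1]$ we have $F_R(\zeta)\simeq0$ uniformly, by Proposition 2. Indeed, the term $\Pi$ contributes only $O(1/R)$, since

$$\|\Pi(h+\zeta w^2+\kappa^2)^{-1}\|\le C,\qquad \|(h'+\zeta w^2+\kappa^2)^{-1}w\|\le C/\kappa$$

by (4.2). The segment $[A,A+1]$ has positive harmonic measure at $\zeta=0$ in the half-plane slit along it. The two-constants theorem [25] therefore gives $F_R(0)\simeq0$, as claimed.

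*Step 4: restoring them.* Let $\kappa=1/R$, $G=(h'+\kappa^2)^{-1}$ and $\Psi_i=Ge_i$. Krein's formula reads

$$(h+\kappa^2)^{-1}=G+\sum_{i,j}(M^{-1})_{ij}|\Psi_i\rangle\langle\Psi_j|,\qquad M_{ij}=\delta_{ij}-\langle e_i,Ge_j\rangle. \tag{6.4}$$

Since $h'\psi_j=e_j$ and $h'$ is coercive on $\mathcal E$, we have $M\to0$ as $\kappa\to0$. Moreover

$$\frac{dM_{ij}}{d(\kappa^2)}=\langle\Psi_i,\Psi_j\rangle. \tag{6.5}$$

Put $G_R=(h'_R+1)^{-1}$ and $G^\circ=(L^\circ+1)^{-1}$. By Agmon's estimate, with a weight that is constant near the origin, both are uniformly bounded on $L^2_{-2}$. The equation $h'\psi_i=e_i$ gives

$$\Phi_i:=R^{\sigma_i-1}U_R\Psi_i=(1-G_R)\,R^{\sigma_i-1}U_R\psi_i .$$

Suppose first that $\sigma_i=1$. The bound $\|\kappa^2Gw\|\le C\kappa$ and the decay of $\psi_i$ give $\Phi_i\simeq U_R\psi_i$.

Now let $\sigma_i=s<1$. The function $\Psi_i^\infty=(1-G^\circ)\psi_i^\infty$ has the profile $2^{1-s}\Gamma(s)^{-1}rK_s(r)\gamma_i$, where $K_s$ is the Macdonald function. Like $w\psi_i^\infty$, it satisfies (6.3). By Step 3, (3.3) and interpolation, $G_RV-VG^\circ$ has norm $O(R^{-\delta})$ on $L^2_{-1}$. So (6.2) gives $w(\Phi_i-V\Psi_i^\infty)\simeq0$.

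For large $R$ we have $(h_R+1)\Phi_i=0$ in $|x|>1$. The IMS identity with the weight $(|x|-1)_+$ then yields

$$\|(|x|-1)_+\Phi_i\|\le\|1_{|x|>1}\Phi_i\| .$$

It follows that $w^{-1}\Phi_i$ is bounded in $L^2$, and so is $w^{-1}V\Psi_i^\infty$. The Cauchy–Schwarz inequality gives $\Phi_i\simeq V\Psi_i^\infty$.

For $\psi_j\in\mathcal K$, the function $U_R\psi_j$ is concentrated in $|x|<R^{-1/2}$ up to $O(R^{-\delta})$, and $V\Psi_i^\infty$ has norm $O(R^{-\delta})$ there. Together with (3.1) and (6.3), this shows that

$$\langle\Phi_i,\Phi_j\rangle\simeq n_i\delta_{ij},$$

where $n_i=\|\Psi_i^\infty\|^2$ if $\sigma_i<1$ and $n_i=1$ otherwise. Integrating (6.5) from $0$, we find

$$M_{ij}=\kappa^{\sigma_i+\sigma_j}\big(n_i\sigma_i^{-1}\delta_{ij}+O(\kappa^\delta)\big).$$

Let $1_{\mathcal K}$ be the projection onto the summand $\mathcal K$. Then (6.4) becomes

$$(h_R+1)^{-1}\simeq I_R\Big(G^\circ+\sum_{\sigma_i<1}\frac{\sigma_i}{n_i}|\Psi_i^\infty\rangle\langle\Psi_i^\infty|+1_{\mathcal K}\Big)I_R^*. \tag{6.6}$$

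On $L^2(r\,dr)$, the difference $(\mathcal B_{-s}+1)^{-1}-(\mathcal B_s+1)^{-1}$ has the kernel $\frac2\pi\sin(\pi s)K_s(r)K_s(r')$. Also $\int_0^\infty K_s^2\,r\,dr=\pi s/(2\sin\pi s)$. So the bracket in (6.6) is exactly $(L+1)^{-1}$.

The second condition in (3.2) follows from this formula, since it holds for $L^\circ$ and each $\Psi_i^\infty$ satisfies (6.3). ∎

## 7. Proof of the theorems

Call a cluster *relevant* if it belongs to a partition in the set $\mathcal T$ of the whole system. If $D$ is relevant and gapless, the members of the partitions in $\mathcal T_D$ are relevant and smaller than $D$. By (A2), Proposition 4 and induction on size, all relevant clusters have property (L). So sections 4–6 apply to the whole system. **Theorem 2** is now Proposition 4.

*Proof of Theorem 1.* Write $z=\Sigma-\kappa^2$ and $\alpha=1/A$. Let $\operatorname{ind}$ denote the largest dimension of a subspace on which a form is positive definite. For a function $\beta\geq c>0$, the Birman–Schwinger principle gives

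$$\operatorname{ind}(B-\beta)=\operatorname{ind}(w^2/\beta-P). \tag{7.1}$$

Put $n(\tau)=\operatorname{ind}(B-\alpha-\tau^2\langle x\rangle^2)$. We claim that

$$n(C\kappa)\le\mathcal N(z)\le n(\alpha\kappa). \tag{7.2}$$

For $\beta=\alpha+\alpha^2\kappa^2\langle x\rangle^2$ we have $(A-1/\beta)w^2\le\kappa^2$. So (7.1) gives the upper bound. For the lower bound, note that $\mathcal N(z)=\operatorname{ind}(w(P+\kappa^2)^{-1}w-\alpha)$. By (4.2),

$$w(P+\kappa^2)^{-1}w\ge B-\kappa^2wP^{-2}w\ge B-C\kappa^2\langle x\rangle^2 .$$

This proves (7.2).

Next we pass to the model. On $L^2(\mathbb R_+;\mathfrak h)$, put

$$\beta_\pm(t)=\alpha\pm\tfrac\alpha2e^{-2\delta t}+\tau^2e^{2t},\qquad n_\pm(\tau)=\operatorname{ind}(B^\circ-\beta_\pm).$$

By Proposition 3, the operators $B-JB^\circ J^*$ and $1_{t>0}(B^\circ-J^*BJ)1_{t>0}$ are small. Their restrictions to balls are compact. Each is therefore of the form $w^\delta T'w^\delta$ with $T'$ compact. On a subspace of finite codimension, independent of $\tau$, each is bounded in the form sense by $\frac\alpha2w^{2\delta}$.

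Suppose that $u$ lies in this subspace and that $B[u]>(\alpha+\tau^2\langle x\rangle^2)[u]$. Then $f=J^*u$ satisfies

$$B^\circ[f]>\big(\alpha-\tfrac\alpha2w^{2\delta}+\tau^2\langle x\rangle^2\big)[u]\ge\beta_-[f].$$

The last step uses that the sets $\Omega_a$ are disjoint and that $\langle x\rangle\ge|x_a|$. Conversely, $\langle x\rangle\le C|x_a|$ on the sets involved in $J$. So the map $f\mapsto Jf$ gives the opposite comparison. We obtain

$$n_+(C\tau)-C\le n(\tau)\le n_-(\tau)+C. \tag{7.3}$$

By the Birman–Schwinger principle again, $n_\pm(\tau)$ is the total number of negative eigenvalues of the operators

$$-\partial_t^2+\lambda_j+W(t)\ \text{ on }L^2(\mathbb R),\qquad W=A-1_{t>0}/\beta_\pm .$$

Only the finitely many $j$ with $\lambda_j<A$ contribute.

Let $t_*=|\log\tau|$. The potential $\lambda_j+W$ is non-negative for $t<0$ and for $t>t_*+C$. Up to $O(1)$, we may therefore count the negative Dirichlet eigenvalues on $[0,t_*]$. On that interval

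$$|W(t)|\le C\big(e^{-2\delta t}+e^{2(t-t_*)}\big).$$

If $\lambda_j\ge0$, the count is at most $\int_0^{t_*}\min(t,t_*-t)|W|\,dt\le C$, by Bargmann's bound. If $\lambda_j<0$, the Prüfer angle gives $\sqrt{|\lambda_j|}\,t_*/\pi+O(1)$, because $\int_0^{t_*}|W|\,dt\le C$.

Finally, $t_*=\frac12|\log(\Sigma-z)|+O(1)$ for the values of $\tau$ that occur in (7.2) and (7.3). This proves (2.2). ∎

*Proof of the assertions in Remark 1.* The first is part of Proposition 4. For the second, let $d=3$, and suppose that the partitions in $\mathcal T$ have at most three members. If $D$ is relevant and gapless, each partition in $\mathcal T_D$ consists of two gapped clusters. By (4.5), $\Lambda_D$ is the restriction to symmetric functions of a sum of copies of $-\Delta_{\mathbb S^2}+\frac14$. Its eigenvalues have the form $(l+\frac12)^2$, so $D$ is regular. ∎

*Proof of Theorem 3.* i) Pairs are regular by the argument just given, and larger proper clusters are regular by $(*)$. All proper clusters with at least two particles have $E_D=0$ and $\mathcal K_D=0$. So $\Sigma=0$, only the free channel is present, and $I=1$.

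For a pair, the only possible exponent below $1$ is $\frac12$. Thus $L_D$ is the point interaction with infinite scattering length if $Z_D\ne0$, and $L_D=-\Delta$ otherwise. For larger proper clusters, $L_D=L_D^\circ$.

We claim that, for every cluster with at least three particles, the functions whose support is compact and avoids triple coincidences form a core for $P^\circ$. By Proposition 1 and (4.3), it suffices to approximate functions with compact support in a patch. There the form is that of $L_b$, up to a bounded term. The claim follows by induction, since a tensor product of cores is a core and cut-offs are bounded in the form norm.

On this core, (4.4) shows that the form (2.1) equals $\mathcal F$. If $\Lambda\ge0$, then $\mathcal F\ge0$. Otherwise $\mathcal F$ takes a negative value, and is unbounded from below by scaling. The assertions now follow from Theorems 1 and 2.

ii) Start with no interaction between identical particles. Suppose that all clusters with at least $3$ and fewer than $n$ particles are subcritical with $E_D=0$. Let $D$ be a proper cluster with $n$ particles. By i), its angular operator is that of its zero-range form, so $\lambda_1>0$. By (5.1),

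$$H_D\ge\tfrac12\lambda_1w^2-C1_{|x|<r}$$

for some $C$ and $r$. The cluster $D$ contains two identical particles. We add to their potential a non-negative radial $C_c^\infty$ function that dominates $C1_{|x|<r}$. Then $D$ becomes subcritical, while smaller clusters remain so. Pairs of identical particles stay subcritical by Hardy's inequality. After finitely many steps, $(*)$ holds. ∎

**Remark 2.** For the system of [6], Theorem 1 improves (1.1) to a bounded remainder. It also settles the case $m=m_*$, left open there. Theorem 3 and Propositions 1 and 2 of [6] compute $\lim\mathcal N(z)/|\log|z||$ for every $m$, and the result is zero at $m=m_*$. By (2.2), the number of negative eigenvalues at the critical mass is finite.

**Remark 3.** Let $d=3$ and let the particles be distinguishable. Suppose that $\mathcal T$ consists of one three-cluster partition and the partitions obtained from it by merging two clusters, and that the merged clusters have no threshold eigenvalue. The local models in (4.5) are then those of three particles with the cluster masses. So $\mathcal C$ is the constant of [4], which is positive if at least two merged clusters are resonant. This gives the exact asymptotics in the situation considered in [13].
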